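\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15cm,textheight=22cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\vv}{{\rm v}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Soliton resolution with a polynomial rate for NLS equations on noncompact metric graphs with localized nonlinearities}
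\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the nonlinear Schr\"odinger flow on weakly trapping metric graphs, with a nonlinearity acting on the compact core. For almost every $C^m$ perturbation of the power nonlinearity, we prove that every $H^1$-bounded solution, however large, is within $\eps$ of a sum of $\eps$-approximate bound states, except during a set of times of measure at most $C\eps^{-A}$. The constants depend on the solution only through its $H^1$ bound. As a consequence, every bounded global solution converges to the set of sums of normalized solutions with disjoint supports. The $L^2$-supercritical regime is included.
\end{abstract}

{\small\noindent Keywords: Nonlinear Schr\"odinger equations; Metric graphs; Localized nonlinearities; Soliton resolution; Relaxation time; Metric entropy.}

\section{Introduction and main results}

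The subject of this paper is the long time behavior of large solutions of
\begin{equation}\label{nls}
i\partial_t u+u''+\kappa(x)f(x,|u|^2)u=0
\end{equation}
on a noncompact metric graph $\cG$ with Kirchhoff conditions, where $\kappa$ equals $1$ on the compact core $\cK$ and $0$ on the half-lines. The model case is $f(x,|u|^2)=|u|^{p-2}$, which describes a nonlinear network connected to linear leads \cite{GSD,No}. A standing wave $e^{i\lambda t}\varphi$ solves \eqref{nls} when $\varphi\in H^1(\cG)$ is a \emph{bound state}, that is,
\begin{equation}\label{stat}
-\varphi''+\lambda\varphi=\kappa(x)f(x,|\varphi|^2)\varphi
\end{equation}
with Kirchhoff conditions. Bound states of prescribed mass are called \emph{normalized solutions}.

The existence theory for \eqref{stat} is well developed. For $p<6$ we refer to \cite{ST,Te}. For $p>6$, Borthwick, Chang, Jeanjean and Soave \cite{BCJS} found a positive solution of every mass, and infinitely many solutions were later obtained in \cite{CGJT}; see also \cite{DJS,GW} for nonlinearities acting on the whole graph. Much less is known about the role of these solutions in the dynamics. Their orbital stability is raised as a problem in \cite{BCJS}, and relaxation towards standing waves is among the open problems of \cite{No}.

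The expected picture is given by the soliton resolution conjecture, and by Komech's conjecture for generic $U(1)$-invariant equations \cite{CKK}: every bounded solution should radiate until only standing waves remain. Resolution for large data is known for some integrable equations and for energy-critical wave equations with symmetry, see for instance \cite{GGM,DKM}. Attraction to standing waves is known for Klein--Gordon and Dirac fields with point or mean field interactions \cite{KK,CKK}. For nonintegrable NLS equations there are results for small data under Fermi golden rule assumptions \cite{SW,CM}. For large data, \cite{Tao,LS,SS} split a bounded solution into a free wave and a localized or weakly localized part, which is not shown to consist of standing waves.

Here we identify the localized part for almost every nonlinearity, and we bound the time that relaxation takes. The bound is polynomial in the accuracy and uniform on bounded sets of $H^1(\cG)$. We know of no earlier estimate of this kind for large solutions of a nonintegrable equation with solitons.

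\subsection*{Basic notations and main results}

The graph $\cG$ is connected and has finitely many edges, among them at least one bounded edge $\e\simeq[0,\ell_\e]$ and at least one half-line. The union of the bounded edges is $\cK$, and that of the half-lines is $\cL$. A \emph{junction} is a vertex carrying a half-line. We write $\e\succ\vv$ if $\e$ is incident at $\vv$, $\varphi'_\e(\vv)$ for the derivative pointing into $\e$, and $\Delta$ for the Kirchhoff Laplacian. The dual of $H^1(\cG)$ is $H^{-1}(\cG)$. A \emph{solution bounded by $B$} on an interval $I$ is a weakly continuous $u:I\to H^1(\cG)$ which solves \eqref{nls} in $H^{-1}(\cG)$ and satisfies $\sup_I\|u(t)\|_{H^1}\le B$.

We need the half-lines to see the high frequency waves of the core. If $\varphi_\e''+k^2\varphi_\e=0$ on each bounded edge, with no vertex condition, let
\[
D_k(\varphi)=\sum_{\vv}\Big(\max_{\e,\e'\succ\vv}|\varphi_\e(\vv)-\varphi_{\e'}(\vv)|+\frac1k\Big|\sum_{\e\succ\vv}\varphi_\e'(\vv)\Big|\Big)+\sum_{\vv\ \rm junction}\max_{\e\succ\vv}|\varphi_\e(\vv)|,
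\]
where only bounded edges are counted. We call $\cG$ \emph{weakly trapping} if there are $\gamma\in[0,1)$ and $C>0$ such that
\begin{equation}\label{H}
\|\varphi\|_{L^\infty(\cK)}\le Ck^\gamma D_k(\varphi)\qquad\text{for all large $k$ and all such $\varphi$.}
\end{equation}
Examples are given in Proposition \ref{prop:graphs} below.

The nonlinearity is $f=f_0+h$. Here $f_0:\cK\times[0,\infty)\to\R$ is any Borel function, bounded on bounded sets, such that $z\mapsto f_0(x,|z|^2)z$ is Lipschitz on bounded subsets of $\mathbb C$, uniformly in $x$. This covers $|z|^{p-2}z$ for every $p>2$, with or without a bounded potential on $\cK$.

The perturbation $h$ is Gaussian. Fix an integer $m\ge1$. Let $Q$ be the disjoint union of the half-strips $(0,\ell_\e)\times(0,\infty)$, and let $\mathcal H$ be the completion of $C_c^\infty(Q;\R)$ for the norm
\[
\|g\|_{\mathcal H}^2=\sum_{|\alpha|\le m+4}\int_Q|\partial^\alpha g(x,s)|^2e^s\,dx\,ds .
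\]
We set $h=\sum_i\xi_ig_i$, where $\{g_i\}$ is an orthonormal basis of $\mathcal H$ and the $\xi_i$ are independent standard Gaussian variables. By the Sobolev embedding, $\sum_i|\partial^\alpha g_i(x,s)|^2\le Ce^{-s}$ for $|\alpha|\le m+2$. Hence the series converges almost surely in $H^{m+2}(Q)\subset C^m_b(Q)$. The law of $h$ does not depend on the basis, and ``almost every $h$'' refers to this law. It gives positive measure to every ball of $C^m_b(Q)$ centered at $0$, so that our results apply to arbitrarily small perturbations of $f_0$.

\begin{theorem}\label{thm:main}
Let $\cG$ be weakly trapping. For almost every $h$ and every $B>0$ there exist $A,C>0$ with the following property. Let $u$ be a solution of \eqref{nls} bounded by $B$ on an interval $I\subset\R$, and let $\eps\in(0,1)$. Then, for all $t\in I$ outside a set of measure at most $C\eps^{-A}$, there are at most $C$ pairs $(\varphi_j,\lambda_j)\in D(\Delta)\times\R$, with $\|\varphi_j\|_{H^1}+|\lambda_j|\le C$, such that
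\begin{itemize}
\item[(i)] $\|u(t)-\sum_j\varphi_j\|_{L^\infty(\cG)}\le\eps$;
\item[(ii)] $\|-\varphi_j''+\lambda_j\varphi_j-\kappa f(x,|\varphi_j|^2)\varphi_j\|_{L^2(\cG)}\le\eps$ for every $j$;
\item[(iii)] on each bounded edge $\e$, at most one $\varphi_j$ satisfies $\|\varphi_j\|_{L^\infty(\e)}>\eps$.
\end{itemize}
\end{theorem}

The theorem bounds the measure of the exceptional times, and not their location, because a wave coming from far away can hit the core at any moment. Its proof rests on a space-time estimate, which plays for \eqref{nls} the role that the dissipation inequality plays for a gradient flow. Let
\[
\osc_u(t)=\sup_{|s|\le1}\big\||u(t+s)|^2-|u(t)|^2\big\|_{L^\infty(\cK)}.
\]

\begin{theorem}\label{thm:diss}
Let $\cG$ be weakly trapping. There is $A_1>0$, depending only on $\cG$ and $m$, such that for almost every $h$, every $B>0$, every $T>2$ and every solution $u$ bounded by $B$ on $[0,T]$,
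\[
\int_1^{T-1}\osc_u(t)^{A_1}\,dt\le C,
\]
with $C$ independent of $u$ and $T$.
\end{theorem}

Bound states may vanish on entire edges \cite{ST}, and standing waves living on different edges can be added. We therefore let $\mathcal S$ be the set of finite, possibly empty, sums of bound states, no two of which are nonzero on the same edge. If $\cG$ is the line or the half-line, such a sum has at most one term.

\begin{corollary}\label{cor:res}
Let $\cG$ be weakly trapping. For almost every $h$ and every solution $u$ bounded in $H^1(\cG)$ on $[0,\infty)$, there are $\varphi(t)\in\mathcal S$ such that
\[
\|u(t)-\varphi(t)\|_{L^\infty(\cG)}\to0\qquad\text{as }t\to+\infty .
\]
Moreover, for each half-line there is $u_+\in L^2(\R)$ such that the spatial Fourier transform of $\big(u(t)-\varphi(t)-e^{it\partial_x^2}u_+\big)1_{\{x>0\}}$ tends to $0$ in $L^2_{\rm loc}(\R\setminus\{0\})$.
\end{corollary}

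If $f_0=|u|^{p-2}$ with $p<6$, conservation of mass and energy bounds every $H^1$ solution, and these results hold for all initial data. If $p\ge6$, they describe every solution for as long as its norm stays below $B$, where $B$ is arbitrary.

\begin{proposition}\label{prop:graphs}
The graph $\cG$ is weakly trapping in each of the following cases:
\begin{itemize}
\item[(a)] $\cG$ is a tree with at most one vertex of degree one, for all edge lengths;
\item[(b)] $\cG$ is any tree, for a dense set of edge lengths;
\item[(c)] $\cK$ is any graph without loops or multiple edges and every vertex is a junction, for almost all edge lengths.
\end{itemize}
\end{proposition}

We now outline the proof. A bounded solution can emit only a finite amount of radiation. So, outside a set of times of measure $O(\eta^{-4})$, it is \emph{$\eta$-quiet}: its radiation on the half-lines is smaller than $\eta$. The main point is to show that, for $\eta$ a fixed power of $\eps$, the density of an $\eta$-quiet solution cannot oscillate by $\eps$.

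Suppose that $|u|^2$ sweeps an interval of length $\eps$ at some point. Then it crosses about $\eps N$ independent random bumps of $h$, of width $1/N$, and each of them emits a wave. A quiet solution has to cancel all these waves. The difficulty is that the solution is arbitrary, and may depend on $h$. However, quiet solutions are determined with great accuracy by far fewer than $\eps N$ parameters. A union bound over these parameters shows that cancellation is exponentially unlikely. Once the density is frozen over a long time, the equation is essentially linear and autonomous, and a spectral argument yields Theorem \ref{thm:main}.

Several ingredients come from elsewhere. The use of the time spectrum to separate radiation from bound states, and the examination of the extreme frequencies, go back to Komech and Komech \cite{KK}. Lemma \ref{lem:squeeze} is a determining modes estimate in the tradition of Foias and Prodi \cite{FP}; see \cite{HR,JL} for related arguments for wave equations. Our notion of ``almost every'' is in the spirit of prevalence \cite{HSY}.

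\begin{remark}
We do not prove these results for $h=0$, and the pure power case remains open. The finite smoothness of $h$ is what makes the emitted waves polynomially large. The exponents that we obtain are far from optimal. In Theorem \ref{thm:main} the rate concerns approximate bound states; we give no rate for the distance to $\mathcal S$.
\end{remark}

\begin{remark}
Condition \eqref{H} fails when $\cG$ has a loop, and it excludes very narrow resonances of the type studied in \cite{GSS}. It would be interesting to know whether Corollary \ref{cor:res} holds on every graph.
\end{remark}

Section \ref{sec:2} collects linear estimates. Section \ref{sec:3} contains the probabilistic argument and the proof of Theorem \ref{thm:diss}. Theorem \ref{thm:main} and Corollary \ref{cor:res} are proved in Section \ref{sec:4}, and Proposition \ref{prop:graphs} in Section \ref{sec:5}.

\section{Some preliminary definitions and results}\label{sec:2}

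In Sections \ref{sec:2}--\ref{sec:4} we assume \eqref{H}, and we set
\[
\theta=\frac{1-\gamma}2,\qquad b(x)=e^{-\dist(x,\cK)},\qquad \|F\|_\sharp=\|F\|_{L^1(\cK)}+\|bF\|_{L^2(\cL)} .
\]
The Fourier transform in time is $\hat w(\tau)=\int e^{i\tau t}w(t)\,dt$, so that $D=i\partial_t$ corresponds to $\tau$. The \emph{time spectrum} of $w$ is the support of $\hat w$. Free waves have their time spectrum in $[0,\infty)$.

\begin{lemma}\label{lem:res}
There are $C,\tau_0>0$ such that, if $\varphi\in D(\Delta)$, $\tau\in\R$ and $\Delta\varphi+\tau\varphi=F$, then
\begin{itemize}
\item[(i)] $\|b\varphi\|_{H^1}\le C(1+|\tau|)^{1/2}\|b\varphi\|_{L^2}+C\|F\|_\sharp$;
\item[(ii)] if $\tau=k^2$ with $k>0$, then on each half-line
\[
(1+k)|\varphi(0)|+|\varphi'(0)|\le C(1+k)\|b\varphi\|_{L^2(\cL)}+C\|bF\|_{L^2(\cL)};
\]
\item[(iii)] if $|\tau|\ge\tau_0$, then $\|b\varphi\|_{L^2}\le C|\tau|^{-\theta}\|F\|_\sharp+C\tau_+^{1/2}\|b\varphi\|_{L^2(\cL)}$.
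\end{itemize}
\end{lemma}

\begin{proof}
Testing the equation with $b^2\bar\varphi$ and using $|b'|\le b$, we obtain
\[
\|b\varphi\|_{H^1}^2\le(\tau+2)\|b\varphi\|_{L^2}^2+C\|F\|_\sharp\|b\varphi\|_{H^1}.
\]
This gives (i), and also (iii) for $\tau\le-4$. If $\tau=k^2$, on each edge we have
\begin{equation}\label{duh}
\varphi(x)=\varphi(0)\cos kx+\varphi'(0)\frac{\sin kx}k+\int_0^x\frac{\sin k(x-y)}kF(y)\,dy .
\end{equation}
The $L^2(0,1)$ norm of the sum of the first two terms is at least $c(|\varphi(0)|+|\varphi'(0)|/(1+k))$, whence (ii). On $\cK$, call $\tilde\varphi$ this sum. By (ii) and the Kirchhoff conditions, $D_k(\tilde\varphi)\le C(k^{-1}\|F\|_\sharp+\|b\varphi\|_{L^2(\cL)})$ for $k\ge1$. Now (iii) follows from \eqref{H} and \eqref{duh}.
\end{proof}

The next lemma shows that a source located in the core is seen on the half-lines at most frequencies.

\begin{lemma}\label{lem:test}
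There exist $\sigma>0$ and continuous real functions $\psi_k$ on $\cK$, depending continuously on $k>0$, with $|\psi_k|+k^{-1}|\psi_k'|\le C$, such that:
\begin{itemize}
\item[(i)] if $k\ge1$, $\varphi\in D(\Delta)$ and $\Delta\varphi+k^2\varphi=F$, then
\[
\Big|\int_\cK F\psi_k\,dx\Big|\le Ck\|b\varphi\|_{L^2(\cL)}+C\|bF\|_{L^2(\cL)};
\]
\item[(ii)] for $\Omega\ge1$ and $\delta\in(0,1)$, let $\cB(x)=[0,1]\cup\{\tau\in[1,\Omega]:|\psi_{\sqrt\tau}(x)|<\delta\}$. Then, for every interval $J_0$ in a bounded edge,
\[
\frac1{|J_0|}\int_{J_0}|\cB(x)|\,dx\le C\big(|J_0|^{-2}+\delta^\sigma\Omega\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix a junction $\vv_0$. We look for $\psi_\e=\alpha_\e\cos kx+\beta_\e\sin kx$, continuous on $\cK$, such that the sum $k^{-1}\sum_{\e\succ\vv}\psi_\e'(\vv)$ over bounded edges is $1$ at $\vv_0$ and $0$ at the other vertices. This is a square linear system whose entries are affine in the $\cos k\ell_\e$ and $\sin k\ell_\e$. We define $\psi_k$ by the numerators in Cramer's rule. Then $\alpha_\e(k)$ and $\beta_\e(k)$ are real polynomials in these sines and cosines, which gives the bounds on $\psi_k$. In Green's formula on $\cK$ for $\varphi$ and $\psi_k$ only the junctions contribute, so that (i) follows from Lemma \ref{lem:res}(ii).

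At $k=i$ the system is invertible, and its solution is a nonzero multiple of the Green function of $1-\partial_x^2$ on $\cK$, which is positive. Thus, for each $\e$, the entire functions $\alpha_\e,\beta_\e$ are not both identically zero. Hence $P=\alpha_\e^2+\beta_\e^2$ is a nonzero sum $\sum_{j=1}^{r}c_je^{i\omega_jk}$ with distinct real $\omega_j$. The translates of $P$ lie in a fixed finite dimensional space and have coefficients of the same moduli, so $\sup_{[n,n+1]}P\ge c>0$ for all $n$. The Tur\'an--Nazarov inequality \cite{Na} states that
\[
\sup_{[n,n+1]}|P|\le(C/|E|)^{r-1}\sup_E|P|
\]
for every $E\subset[n,n+1]$ of positive measure. Therefore $|\{k\in[n,n+1]:P(k)<\delta\}|\le C\delta^\sigma$ for some $\sigma\in(0,1/2]$, and $|\{\tau\in[0,\Omega]:P(\sqrt\tau)<\delta\}|\le C\delta^\sigma\Omega$. Finally, if $P(k)\ge\delta$ and $k\ge1/|J_0|$, the proportion of $x\in J_0$ with $|\psi_k(x)|<\delta$ is at most $C\delta^{1/2}$. This proves (ii).
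\end{proof}

We now separate the radiation from the rest of a solution on a half-line.

\begin{lemma}\label{lem:rad}
Let $U\in L^\infty(\R;H^1(0,\infty))$ have compact support in time and solve $i\partial_tU+U''=R$ for $x>0$, with $R\in L^1_tL^2_x$ extended by zero to $x<0$. Then $U=U^r+U^b$ for $x>0$, where $U^b$ solves the free equation and has its time spectrum in $(-\infty,0]$, and
\begin{equation}\label{Ur}
U^r(t)=-i\int_{-\infty}^te^{i(t-s)\partial_x^2}R(s)\,ds+e^{it\partial_x^2}w,\qquad\|w\|_{L^2(\R)}\le\|R\|_{L^1_tL^2_x}.
\end{equation}
In particular $\|U^r\|_{L^4_tL^\infty_x}\le C\|R\|_{L^1_tL^2_x}$, by the Strichartz estimate on $\R$ \cite{Ca}.
\end{lemma}

\begin{proof}
For large $t$ the first term of \eqref{Ur} equals $e^{it\partial_x^2}d$, with $\|d\|_{L^2}\le\|R\|_{L^1_tL^2_x}$. Let $-w$ be the part of $d$ with positive spatial frequencies. Then $U^r$ is a right-moving free wave near $t=-\infty$ and a left-moving one near $t=+\infty$. Hence $U^b=U-U^r$ tends to $0$ in $L^2(0,\infty)$ as $|t|\to\infty$.

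Let $Z=\chi(D)U^b$ with $\chi\in C_c^\infty(0,\infty)$. Then $Z$ is smooth in $t$ with values in $H^2(0,\infty)$, solves the free equation, and has the same decay. Choose cut-offs $\zeta_n(t)$ equal to $1$ on $[-n,n]$, with $\|\zeta_n'\|_{L^1}=2$. Fix $x_0\ge0$ and let $\tilde Z(t,k)=\int_{x_0}^\infty Z(t,x)\sin k(x-x_0)\,dx$. Since $i\partial_t\tilde Z=k^2\tilde Z-kZ(t,x_0)$, we have
\[
k\int e^{ik^2t}\zeta_n(t)Z(t,x_0)\,dt=i\int e^{ik^2t}\zeta_n'(t)\tilde Z(t,k)\,dt\longrightarrow0\quad\text{in }L^2(dk).
\]
Thus $\hat Z(\cdot,x_0)=0$ on $(0,\infty)$, and so $Z=0$.
\end{proof}

We write $\cN(u)=\kappa f(x,|u|^2)u$. Let $u$ be a solution bounded by $B$ on $[0,T]$, $T>2$. Take $\zeta\in C_c^\infty(0,T)$ with $0\le\zeta\le1$, $\zeta=1$ on $[1,T-1]$ and $|\zeta'|\le2$, and set $U=\zeta u$. After replacing $B$ by a larger integer, independent of $u$ and $T$, we have $\|h\|_{C^1}\le B$ and
\begin{equation}\label{bounds}
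\|U\|_{L^\infty(\R;H^1)}\le B,\qquad\|\partial_tU\|_{L^\infty(\R;H^{-1})}\le B .
\end{equation}
From now on constants may depend on $\cG$, $f_0$, $m$ and $B$. By interpolation, \eqref{bounds} implies
\begin{equation}\label{holder}
|U|\le C,\qquad|U(t,x)-U(s,y)|\le C\big(|t-s|^{1/4}+\dist(x,y)^{1/2}\big).
\end{equation}
The error
\begin{equation}\label{R}
R=i\partial_tU+\Delta U+\cN(U)
\end{equation}
is bounded in $L^2(\cG)$ and vanishes outside two time intervals of length one. Applying Lemma \ref{lem:rad} on each half-line, we obtain
\begin{equation}\label{Phi}
\|\Phi\|_{L^4(\R)}\le C,\qquad\text{where }\Phi(t)=\|U^r(t)\|_{L^\infty(\cL)}+\|R(t)\|_{L^2(\cG)} .
\end{equation}

\section{Quiet solutions for almost every nonlinearity}\label{sec:3}

Let $M\ge2$ be a number which will be fixed in terms of $\cG$ and $m$. Constants may depend on $M$, but no exponent will. We choose a smooth weight $a>0$ on $\R$ with
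\[
a(0)=1,\qquad a(t)\asymp(1+|t|)^{-M},\qquad|a'|+|a''|\le Ca,\qquad{\rm supp}\,\hat a\subset[-1,1].
\]
For instance, $a$ can be a multiple of $(1+t^2)^{-M/2}*|g|^2$ with $0\ne\hat g\in C_c^\infty(-\frac12,\frac12)$. For functions of $(t,x)$, $\|\cdot\|$ is the norm of $L^2(\R\times\cG)$, and
\[
\|S\|_Y=\int_\cK\|S(\cdot,x)\|_{L^2(\R)}\,dx+\|bS\|_{L^2(\R\times\cL)}\le C\|bS\| .
\]
By the Minkowski inequality and Plancherel's theorem, $\int\|\hat S(\tau)\|_\sharp^2\,d\tau\le C\|S\|_Y^2$.

\begin{definition}
Let $\|h\|_{C^1}\le B$ and $\eta\in(0,1)$. A function $U$ on $\R\times\cG$ satisfying \eqref{bounds} is \emph{$\eta$-quiet} if, with $R$ given by \eqref{R} and $V=aU$,
\[
\|aR\|\le\eta\qquad\text{and}\qquad\|b\hat V\|_{L^2((1,\infty)\times\cL)}\le\eta .
\]
\end{definition}

Until the end of the proof of Proposition \ref{prop:quiet}, constants are uniform in $h$ subject to $\|h\|_{C^1}\le B$. Note that
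\begin{equation}\label{eqV}
i\partial_tV+\Delta V=ia'U-a\cN(U)+aR .
\end{equation}
For large $\Lambda$, we divide $\R\times\cG$ into rectangles with sides between $\Lambda^{-2}/2$ and $\Lambda^{-2}$. We denote by $\Pi_\Lambda$ the orthogonal projection onto the functions which are constant on each rectangle.

\begin{lemma}\label{lem:squeeze}
Let $\|w\|_{L^2_tH^1}+\|\partial_tw\|_{L^2_tH^{-1}}\le C$. Assume that $i\partial_tw+\Delta w=S\in L^2(\R\times\cG)$ and $\|b\hat w\|_{L^2((1,\infty)\times\cL)}\le2\eta$. Then, for all large $\Lambda$,
\[
\|bw\|\le C\big(\|\Pi_\Lambda(bw)\|+\Lambda^{-\theta}\|S\|_Y+\eta^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Write $w=w_1+w_2+w_3$, by restricting $\hat w$ to $|\tau|\le\Lambda$, to $\Lambda<|\tau|\le1/\eta$, and to the remaining frequencies. First,
\[
\|w_3\|^2\le C\eta\int\|\hat w\|_{H^1}\|\tau\hat w\|_{H^{-1}}\,d\tau\le C\eta .
\]
Next, $\|bw_2\|\le C\Lambda^{-\theta}\|S\|_Y+C\eta^{1/2}$ by Lemma \ref{lem:res}(iii). Finally, by Lemma \ref{lem:res}(i), the space-time gradient of $bw_1$ has norm at most $C(\Lambda\|bw\|+\|S\|_Y)$. The Poincar\'e inequality on each rectangle gives
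\[
\|(1-\Pi_\Lambda)(bw_1)\|\le C\Lambda^{-1}(\|bw\|+\|S\|_Y).
\]
Adding these estimates and absorbing $C\Lambda^{-1}\|bw\|$, we conclude.
\end{proof}

\begin{lemma}\label{lem:reg}
If $U$ is $\eta$-quiet, then $\|ab\,(U(\cdot+s)-U)\|\le C(|s|+\eta^{1/2})$ for $|s|\le1$.
\end{lemma}

\begin{proof}
Let $w=V(\cdot+s)-V$, which differs from $a(U(\cdot+s)-U)$ by $O(|s|)$ in $L^2(\R\times\cG)$. By \eqref{eqV} and the Lipschitz property of $\cN$, Lemma \ref{lem:squeeze} applies to $w$ with $\|S\|_Y\le C(\|bw\|+|s|+\eta)$. The integral of $w$ over a time interval is a difference of two integrals of $V$ over intervals of length $|s|$. Since $\|V(t)\|_{L^2}\le Ba(t)$, it follows that $\|\Pi_\Lambda(bw)\|\le C_\Lambda|s|$. It remains to fix $\Lambda$ so large that $C\Lambda^{-\theta}\|bw\|$ can be absorbed.
\end{proof}

We come to the central result of the paper.

\begin{proposition}\label{prop:quiet}
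There are $A_0$ and $M$, depending only on $\cG$ and $m$, such that the following holds for almost every $h$ and every integer $B\ge\|h\|_{C^1}$. If $\eps\in2^{-\mathbb N}$ is small enough, then every $\eps^{A_0}$-quiet function $U$ satisfies $\osc_U(0)\le\eps$.
\end{proposition}

\begin{proof}
Fix $B$. With $\sigma$ as in Lemma \ref{lem:test}, we define the following powers of $\eps$:
\begin{equation}\label{param}
\delta=\eps^{75/\sigma},\quad\Lambda=(\eps^{26}\delta)^{-1/\theta},\quad N=\Lambda^4\eps^{-60},\quad\Omega=\eps^{-25}N,\quad\eta=N^{-8m-44}=:\eps^{A_0}.
\end{equation}
We take $M=A_0+1$. Throughout the proof, $\eps$ is small in terms of the constants.

\medskip
\emph{Step 1) Reduction to a small interval.} Let $U$ be $\eta$-quiet with $\osc_U(0)>\eps$, and let $\tilde U$ be its mollification in time at scale $N^{-8}$. Since $\eta^{1/2}\le N^{-8}$, estimate \eqref{holder} and Lemma \ref{lem:reg} give
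\begin{equation}\label{moll}
|\tilde U-U|\le CN^{-2},\qquad\|ab\,\partial_t\tilde U\|\le C .
\end{equation}
We claim that there is $x_1\in\cK$ with
\begin{equation}\label{x1}
\sup_{|t|\le1}\big||U(t,x_1)|^2-|U(0,x_1)|^2\big|\ge\frac\eps2,\quad\int a^2|\partial_t\tilde U(t,x_1)|^2dt\le\eps^{-3},\quad|\cB(x_1)|\le\eps^{74}\Omega .
\end{equation}
Indeed, by \eqref{holder} the first condition holds on an interval $J_0$ of length $c\eps^2$. By \eqref{moll} and Lemma \ref{lem:test}(ii), the other two quantities have averages over $J_0$ at most $C\eps^{-2}$ and $C\eps^{75}\Omega$.

Divide $\cK$ into $O(N^4)$ closed intervals $J$ of length between $N^{-4}/2$ and $N^{-4}$. Let $\mathcal E_J$ be the set of $h$ with $\|h\|_{C^1}\le B$ for which \eqref{x1} holds for some $\eta$-quiet $U$ and some $x_1\in J$. This set is closed in $H^{m+2}(Q)$, by \eqref{holder}, the Arzel\`a--Ascoli theorem and lower semicontinuity. By the Borel--Cantelli lemma, it suffices to prove that
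\begin{equation}\label{goal}
\mathbb P(\mathcal E_J)\le2e^{-1/\eps}.
\end{equation}

\emph{Step 2) Independent bumps of the nonlinearity.} Let $\varrho\ge0$ be a fixed smooth bump, rescaled so that its support lies in the interior of $J$ and $\int\varrho\,dx=1$. Let $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\chi(1/2)=1$. Fix $n\le CN$ such that $N|U|^2<n$ whenever \eqref{bounds} holds, and set
\[
\chi_j(s)=e^{-j/(2N)}\chi(Ns-j),\qquad h_j(x,s)=\nu\varrho(x)\chi_j(s),\qquad0\le j<n,
\]
where $\nu^{-1}=\|\varrho\chi_0\|_{\mathcal H}\le CN^{4m+20}$. In particular
\begin{equation}\label{nu}
\eta^{1/2}\le\nu/N .
\end{equation}
The $h_j$ are orthonormal in $\mathcal H$. Hence we may write $h=h^\perp+\sum_j\xi_jh_j$, where $\xi\in\R^n$ is a standard Gaussian vector independent of $h^\perp$. We condition on $h^\perp$, and write $\cN_\xi$ for the nonlinearity. Let $\Xi$ be the set of $\xi\in[-1/\eps,1/\eps]^n$ such that $h\in\mathcal E_J$. The complement of this cube has probability at most $2ne^{-1/(2\eps^2)}\le e^{-1/\eps}$. So it is enough to show that $\mathbb P(\Xi)\le e^{-1/\eps}$.

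For each $\xi\in\Xi$ choose $U_\xi$ and $x_\xi$ as in the definition of $\mathcal E_J$, and let $V_\xi=aU_\xi$. Outside the region $|t|\le1/\eps$, $\dist(x,\cK)\le1/\eps$, the function $bV_\xi$ has $L^2$ norm at most $C\eps^{M-1}=C\eta$. This region meets $O(\Lambda^4\eps^{-2})$ rectangles, and $\|bV_\xi\|\le C$. Covering a ball of this dimension by balls of radius $\eta$, we divide $\Xi$ into at most $\exp(\Lambda^4\eps^{-3})$ classes, in such a way that
\begin{equation}\label{class}
\|\Pi_\Lambda(bV_\xi-bV_{\xi^*})\|\le\eta^{1/2}\qquad\text{for $\xi,\xi^*$ in the same class.}
\end{equation}
We now fix a class and an element $\xi^*$ of it.

\medskip
\emph{Step 3) Many bumps emit at visible frequencies.} Let
\[
z(t)=\tilde U_{\xi^*}(t,x_{\xi^*}),\qquad q_j=a\,\chi_j(|z|^2)\,z,\qquad\mathcal A=[0,\Omega]\setminus\cB(x_{\xi^*}).
\]
The $q_j$ have disjoint supports, and \eqref{x1} gives
\[
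\sum_j\|q_j\|_{L^1}\le C,\qquad\sum_j\|q_j'\|_{L^2}^2\le CN^2\eps^{-3},\qquad\sum_j\Big|{\rm Im}\int\bar q_jq_j'\,dt\Big|\le\int a^2|zz'|\,dt\le C\eps^{-3/2}.
\]
On $[-1,1]$ the function $|z|^2$ sweeps an interval of length $\eps/3$. Looking at the upper half of this interval, we find at least $\eps N/10$ indices with $\|q_j\|_{L^\infty}^2\ge c\eps$. By Chebyshev's inequality, at least $\eps N/20$ of them, which we call \emph{active}, also satisfy
\begin{equation}\label{active}
\|q_j\|_{L^1}\le\frac{\eps^{-2}}N,\qquad\|q_j'\|_{L^2}^2\le\eps^{-5}N,\qquad\Big|{\rm Im}\int\bar q_jq_j'\,dt\Big|\le\frac{\eps^{-3}}N .
\end{equation}

Let $j$ be active. From $\|q_j\|_{L^\infty}^2\le\|q_j\|_{L^2}\|q_j'\|_{L^2}$ we get $\|q_j\|_{L^2}^2\ge c\eps^7/N$. Since $|\hat q_j|^2\le\eps^{-4}N^{-2}$, the frequencies $|\tau|\le\eps^{12}N$ contribute at most $2\eps^8/N$ to $\int|\hat q_j|^2$. Thus $\int|\tau||\hat q_j|^2\ge c\eps^{19}$. By the last bound in \eqref{active}, $|\int\tau|\hat q_j|^2|\le C\eps^{-3}/N$, and therefore
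\[
\int_0^\infty\tau|\hat q_j|^2\,d\tau\ge c\eps^{19}.
\]
In this integral, the frequencies $\tau>\Omega$ contribute at most $C\eps^{-5}N/\Omega=C\eps^{20}$. The set $\cB(x_{\xi^*})$ contributes at most $\Omega\cdot\eps^{74}\Omega\cdot\eps^{-4}N^{-2}=\eps^{20}$. Hence $\int_{\mathcal A}|\hat q_j|^2\ge c\eps^{19}/\Omega=c\eps^{44}/N$.

Regard $L^2(\mathcal A)$ as a real Hilbert space, and define $\Gamma:\R^n\to L^2(\mathcal A)$ by $\Gamma d=\sum_jd_j\hat q_j$. Let $s_i$ be the singular values of its restriction to the active coordinates. The $q_j$ are orthogonal in $L^2(\R)$, with $\|q_j\|_{L^2}^2\le C\|q_j\|_{L^1}$. We have thus proved that
\begin{equation}\label{sing}
\sum_is_i^2\ge\eps^{46},\qquad\max_is_i^2\le\omega:=\eps^{-3}/N .
\end{equation}

\emph{Step 4) The emission is almost constant on the class.} Let $\xi$ belong to the class, and set
\[
d=\xi-\xi^*,\qquad q=\sum_jd_jq_j,\qquad w=V_\xi-V_{\xi^*}.
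\]
Since $|d_j|\le2/\eps$, we have $\|q\|_{L^2}\le C/\eps$. By \eqref{eqV}, $i\partial_tw+\Delta w=S$ with
\[
S=i\frac{a'}aw-a\big(\cN_\xi(U_\xi)-\cN_\xi(U_{\xi^*})\big)+a(R_\xi-R_{\xi^*})-\nu\varrho\,a\sum_jd_j\chi_j(|U_{\xi^*}|^2)U_{\xi^*}.
\]
The map $y\mapsto\sum_jd_j\chi_j(|y|^2)y$ has Lipschitz constant at most $CN/\eps$. Also, $|U_{\xi^*}(t,x)-z(t)|\le CN^{-2}$ for $x\in J$, by \eqref{holder} and \eqref{moll}. In view of \eqref{nu}, we obtain
\[
S=-\nu\varrho(x)q(t)+S_1,\qquad\|S_1\|_Y\le C\|bw\|+\frac{C\nu}{\eps N}.
\]
Lemma \ref{lem:squeeze}, with \eqref{class} and \eqref{nu}, gives $\|bw\|\le C\Lambda^{-\theta}(\|bw\|+\nu/\eps)$. Consequently
\[
\|S_1\|_Y\le C\nu\Lambda^{-\theta}/\eps=C\nu\delta\eps^{25}.
\]

If $k^2\in\mathcal A$, then $1<k\le N$ and $|\int\varrho\psi_k\,dx|\ge\delta-Ck|J|\ge\delta/2$. Lemma \ref{lem:test}(i), applied to $\hat w(k^2)$, shows that for almost every such $k$
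\[
\nu\delta|\hat q(k^2)|\le C\|\hat S_1(k^2)\|_\sharp+CN\|b\hat w(k^2)\|_{L^2(\cL)} .
\]
Taking the $L^2(\mathcal A)$ norm, we find $\nu\delta\|\Gamma d\|\le C\nu\delta\eps^{25}+CN\eta$. By \eqref{param} and \eqref{nu}, this yields
\begin{equation}\label{slab}
\|\Gamma\xi-\Gamma\xi^*\|_{L^2(\mathcal A)}\le\eps^{24}.
\end{equation}

\emph{Step 5) Conclusion.} The operator $\Gamma$ is fixed once $h^\perp$ and the class are fixed. Let $\xi$ be a standard Gaussian vector. Conditioning on the inactive coordinates and computing the Gaussian integral, we get from \eqref{sing}
\[
\mathbb E\exp\Big(-\frac{\|\Gamma\xi-\Gamma\xi^*\|^2}{2\omega}\Big)\le\prod_i\Big(1+\frac{s_i^2}\omega\Big)^{-1/2}\le\exp\Big(-\frac{\eps^{46}}{4\omega}\Big).
\]
By Markov's inequality, \eqref{slab} has probability at most $\exp(-\eps^{46}/(8\omega))=\exp(-\Lambda^4\eps^{-11}/8)$. Summing over the classes,
\[
\mathbb P(\Xi)\le\exp\big(\Lambda^4\eps^{-3}-\Lambda^4\eps^{-11}/8\big)\le e^{-1/\eps},
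\]
and \eqref{goal} follows.
\end{proof}

From now on $h$ is fixed as in Proposition \ref{prop:quiet}, and constants may depend on it.

\begin{proof}[Proof of Theorem \ref{thm:diss}]
Let $U=\zeta u$ as in Section \ref{sec:2}. On the half-lines, $a(\cdot-t_0)U^b$ has its time spectrum in $(-\infty,1]$. Hence $U(\cdot+t_0)$ is $\eta$-quiet as soon as $C\|a(\cdot-t_0)\Phi\|_{L^2}\le\eta$. By \eqref{Phi} and Young's inequality,
\[
\int\|a(\cdot-t_0)\Phi\|_{L^2}^4\,dt_0\le C,
\]
so this fails only on a set of measure $C\eta^{-4}$. Proposition \ref{prop:quiet} then gives
\begin{equation}\label{dist}
|\{t\in\R:\osc_U(t)>\eps\}|\le C\eps^{-4A_0}
\end{equation}
for small dyadic $\eps$, and thus for all $\eps\in(0,1)$. Since $\osc_U$ and $\osc_u$ are bounded, and coincide for $2\le t\le T-2$, the theorem holds with $A_1=4A_0+1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:4}

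It suffices to treat $I=[0,T]$ with $T>2$, with constants independent of $T$. We may also assume that $\eps$ is small, and prove (i) and (ii) with $C\eps$ in place of $\eps$. Let $U=\zeta u$ as before.

For $t_0\in[1,T-1]$, let $W=\kappa f(x,|u(t_0)|^2)$, so that $|W|\le C$. Let $H=-\Delta-W$, and let $H_\cK$ be the same operator on the compact graph $\cK$, with Kirchhoff conditions. By Lemma \ref{lem:res}(iii), in which the term $W\varphi$ can be absorbed, there is a constant $\tau^*$ such that
\begin{equation}\label{high}
\|\varphi\|_{L^2(\cK)}\le C\|(\tau-H)\varphi\|_{L^2}+C\tau^{1/2}\|b\varphi\|_{L^2(\cL)}\qquad\text{for }\tau\ge\tau^*,\ \varphi\in D(\Delta).
\end{equation}
Let $\Sigma$ consist of $0$, the negative eigenvalues of $H$, and the eigenvalues of $H_\cK$ not exceeding $\tau^*+1$. By the min-max principle, $\Sigma\subset[-C,C]$ has at most $n$ elements, with $n$ independent of $u$ and $t_0$. We set
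\[
\beta=\eps^{4\cdot3^{n+1}},\qquad\Theta=\beta^{-6n^2},\qquad a_\Theta(t)=a(t/\Theta).
\]
We call $t_0\in[1,T-1]$ \emph{good} if
\[
\osc_U(t_0+l)\le\Theta^{-5}\ \text{ for all integers }|l|\le\Theta^2,\qquad\|a_\Theta(\cdot-t_0)\Phi\|_{L^2}\le\Theta^{-1/2}.
\]
By \eqref{dist} and \eqref{Phi}, the other times of $[0,T]$ have measure at most $C\Theta^{20A_0+4}=C\eps^{-A}$. We fix a good time and translate it to $0$. Then
\begin{equation}\label{frozen}
\big||U(t,x)|-|u(0,x)|\big|\le\Theta^{-1}\qquad\text{for }|t|\le\Theta^2,\ x\in\cK .
\end{equation}

Among the intervals $(\beta^{i+1},\beta^i)$, $0\le i<n^2$, one contains no distance between two points of $\Sigma$. Write it as $(\delta,\delta/\beta)$, so that $\Theta^{-1/6}\le\delta\le\beta$. Then $|\tau-\tau'|\le\delta$ is an equivalence relation on $\Sigma$. We choose representatives $\tau_j$ of its classes; their mutual distances are at least $\delta/\beta$.

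\begin{lemma}\label{lem:dec}
There are $\varphi_j\in D(\Delta)$ with $\|\varphi_j\|_{H^1}\le C$ and $\|(\tau_j-H)\varphi_j\|_{L^2}\le C\delta$, such that
\begin{equation}\label{dec}
\Big\|U(t)-\sum_je^{-i\tau_jt}\varphi_j\Big\|_{L^\infty(\cG)}\le C\delta^{1/4}+C\delta|t|\qquad\text{for all }t\in\R .
\end{equation}
\end{lemma}

\begin{proof}
Our assumptions on $f$ imply that, for bounded $y,y'\in\mathbb C$,
\begin{equation}\label{lip}
\big|\big(f(x,|y|^2)-f(x,|y'|^2)\big)y\big|\le C\big||y|-|y'|\big| .
\end{equation}
Let $V=a_\Theta U$. By \eqref{frozen}, \eqref{lip} and the decay of $a$, the function
\[
Z=(D-H)V=ia_\Theta'U+a_\Theta R+a_\Theta(WU-\cN(U))
\]
satisfies $\|Z\|\le C\Theta^{-1/2}$. On $\cL$, let $V^r=a_\Theta U^r$. Then $\|V^r\|_{L^2_tL^\infty(\cL)}\le\Theta^{-1/2}$, and $\hat V=\hat V^r$ on $\cL$ for $\tau>1/\Theta$.

For almost every $\tau$ with $\dist(\tau,\Sigma)\ge\delta$, we claim that
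\begin{equation}\label{away}
\begin{aligned}
\|\hat V(\tau)\|_{L^2(\cG)}&\le\delta^{-1}\|\hat Z(\tau)\|_{L^2}&&\text{if }\tau<0,\\
\|\hat V(\tau)\|_{L^2(\cK)}&\le C\delta^{-1}\big(\|\hat Z(\tau)\|_{L^2}+(1+\tau)^{1/2}\|b\hat V^r(\tau)\|_{L^2(\cL)}\big)&&\text{if }\tau>0.
\end{aligned}
\end{equation}
The first line is the spectral theorem for $H$. For $\tau\ge\tau^*$ the second follows from \eqref{high}. For $0<\tau<\tau^*$, note that $(\tau-H_\cK)\hat V|_\cK$ equals $\hat Z$ plus Dirac masses at the junctions, which are bounded by Lemma \ref{lem:res}(ii). It then suffices to use that $(\tau-H_\cK)^{-1}:H^{-1}(\cK)\to L^2(\cK)$ has norm at most $C/\delta$.

Take $\vartheta\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, and set
\[
V_j=\vartheta\Big(\frac{D-\tau_j}\delta\Big)V,\qquad V_*=\vartheta(\delta D)V-\sum_jV_j,\qquad\varphi_j=V_j(0).
\]
These multipliers are convolutions with kernels bounded in $L^1$. So $V_j(t)$ and $V_*(t)$ are bounded in $H^1$, and $|V-\vartheta(\delta D)V|\le C\delta^{1/4}$ by \eqref{holder}.

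The time spectrum of $V_*$ lies in $\{|\tau|\le3/\delta,\ \dist(\tau,\Sigma)\ge\delta\}$. We use Fourier inversion, the Cauchy--Schwarz inequality, \eqref{away} and $\Theta^{-1/2}\le\delta^3$. They show that the negative frequency part of $V_*(t)$ is $O(\delta)$ in $L^2(\cG)$, while its positive frequency part is $O(\delta)$ in $L^2(\cK)$. On $\cL$ the latter involves only $V^r$, and is $O(\delta)$ in $L^\infty(\cL)$. Together with the $H^1$ bound, this gives $\|V_*(t)\|_{L^\infty}\le C\delta^{1/2}$.

Finally, $(D-\tau_j)V_j$ is the convolution of $V$ with a kernel of $L^1$ norm $C\delta$. Thus $\|V_j(t)-e^{-i\tau_jt}\varphi_j\|_{H^1}\le C\delta|t|$, and
\[
\|(\tau_j-H)\varphi_j\|_{L^2}\le C\delta+C\delta^{1/2}\|Z\|\le C\delta .
\]
Since $|a_\Theta(t)-1|\le C\delta|t|$, estimate \eqref{dec} follows.
\end{proof}

\begin{lemma}\label{lem:one}
On each bounded edge $\e$, at most one $\varphi_j$ satisfies $\|\varphi_j\|_{L^\infty(\e)}>\eps$.
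\end{lemma}

\begin{proof}
There are at most $n$ numbers $\|\varphi_j\|_{L^\infty(\e)}$. Hence, for some $\alpha=\eps^{3^i}$ with $0\le i\le n$, none of them lies in $(\alpha^3,\alpha]$. Note that $\beta^{1/4}\le\alpha^3$. Call $j$ \emph{large} if $\|\varphi_j\|_{L^\infty(\e)}>\alpha$, and suppose that there are at least two large indices. Let $t_1=\beta^{1/2}/\delta$. By \eqref{frozen} and \eqref{dec},
\[
\Big|\sum_{j\ \rm large}e^{-i\tau_jt}\varphi_j(x)\Big|^2=|u(0,x)|^2+O(\alpha^3)\qquad\text{for }0\le t\le t_1,\ x\in\e .
\]
Let $\tau_+$ and $\tau_-$ be the greatest and the least $\tau_j$ with $j$ large, and let $\varphi_\pm$ be the corresponding functions. We multiply the identity by $e^{i(\tau_+-\tau_-)t}$ and average over $[0,t_1]$. Every term other than $\varphi_+\bar\varphi_-$ and the error has frequency at least $\delta/\beta$, so its average is $O(\beta^{1/2})$. Hence $|\varphi_+\varphi_-|\le C\alpha^3$ on $\e$.

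The functions $g_\pm=\varphi_\pm/\|\varphi_\pm\|_{L^\infty(\e)}$ therefore satisfy
\[
\|g_\pm\|_{L^\infty(\e)}=1,\qquad\|g_\pm''+(\tau_\pm+W)g_\pm\|_{L^2(\e)}\le C\eps,\qquad\|g_+g_-\|_{L^\infty(\e)}\le C\eps .
\]
If this happened along a sequence $\eps\to0$, then a subsequence of the $g_\pm$ would converge in $C^1(\e)$, and the bounded coefficients $\tau_\pm+W$ would converge weakly-$*$. The limits would be nontrivial solutions of linear second order equations, with vanishing product. This is impossible, since each has finitely many zeros.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $\lambda_j=-\tau_j$. Point (i) is \eqref{dec} at $t=0$, and (iii) is Lemma \ref{lem:one}. For each $j$ and each bounded edge, either $|\varphi_j|\le\eps$ or $|u(0)-\varphi_j|\le C\eps$ on that edge. In both cases $|W\varphi_j-\cN(\varphi_j)|\le C\eps$, by the boundedness of $f$ or by \eqref{lip}. So (ii) follows from Lemma \ref{lem:dec}.
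\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:res}]
Let $t_l\to\infty$. The exceptional sets of Theorem \ref{thm:main} have finite measure. Thus there are $\eps_l\to0$ and $s_l$, with $s_l-t_l\to0$, such that (i)--(iii) hold at time $s_l$ with $\eps=\eps_l$. Along a subsequence, the number of terms is constant, the $\lambda_j$ converge, and the $\varphi_j$ converge locally uniformly to solutions of \eqref{stat} in $H^1(\cG)$. The convergence is uniform on $\cG$. Otherwise, translating along a half-line, we would obtain a nonzero solution of $\varphi''=\lambda\varphi$ in $H^1(\R)$.

By (iii), at most one limit is nonzero on each bounded edge. The same is true on each half-line, because a bound state which is nonzero there equals $ce^{-\sqrt\lambda x}$ with $\lambda>0$, and so does not vanish at the junction. By \eqref{holder}, $u(t_l)$ converges uniformly, along the subsequence, to an element of $\mathcal S$. This proves the first claim, with $\|\varphi(t)\|_{H^1}\le B$.

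Now fix a half-line. We apply Lemma \ref{lem:rad} to $\zeta u$, and let $T\to\infty$ keeping $\zeta$ fixed on $[0,1]$. Taking a weak limit of $w$ in \eqref{Ur}, we obtain a free solution $Y\in C_b(\R;L^2(0,\infty))$, with time spectrum in $(-\infty,0]$, and $u_+\in L^2(\R)$ such that $Y(t)=u(t)-e^{it\partial_x^2}u_+$ for $t\ge1$.

Let $\rho_L(x)=\rho(x/L)$, where $\rho$ is smooth, vanishes for $x\le1$ and equals $1$ for $x\ge2$. Then $(D+\partial_x^2)(\rho_LY)=2(\rho_L'Y)'-\rho_L''Y$ is $O(1/L)$ in $L^\infty_tH^{-1}(\R)$. Let $\chi\in C_c^\infty(\R\setminus\{0\})$, with $k^2\ge3c>0$ on its support. Let $\vartheta_1$ be smooth, equal to $1$ for $\tau\le c$ and to $0$ for $\tau\ge2c$. The symbol $\chi(k)\vartheta_1(\tau)/(\tau-k^2)$ belongs to $H^1_\tau H^1_k$, so its inverse Fourier transform in $\tau$ belongs to $L^1_tL^\infty_k$. Applying this multiplier, we get
\[
\sup_t\|\chi(-i\partial_x)(\rho_LY(t))\|_{L^2}\le C_\chi/L .
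\]
The same bound holds for $\varphi(t)$, which on the half-line is the value at $s=0$ of a free solution $ce^{i\lambda s-\sqrt\lambda x}$ with $\lambda>0$. On the other hand, for fixed $L$, we have $(1-\rho_L)(Y(t)-\varphi(t))\to0$ in $L^2(0,\infty)$, by the first claim and the local decay of free waves. We conclude by letting $t\to\infty$ and then $L\to\infty$.
\end{proof}

\section{Proof of Proposition \ref{prop:graphs}}\label{sec:5}

We write $D_k=D_k(\varphi)$, and recall that $|\varphi_\e|^2+k^{-2}|\varphi_\e'|^2$ is constant on each edge.

\medskip
\emph{Case (a).} Root $\cK$ at the vertex of degree one of $\cG$, or anywhere if there is none. All the other leaves of $\cK$ are junctions. We show that $\varphi_\e$ and $k^{-1}\varphi_\e'$ are $O(D_k)$, going from the leaves to the root. The lower end $\vv$ of $\e$ is a junction or belongs to an edge already treated, so $\varphi_\e(\vv)=O(D_k)$. All the other bounded edges at $\vv$ have been treated, so $k^{-1}\varphi_\e'(\vv)=O(D_k)$. Thus \eqref{H} holds with $\gamma=0$.

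\medskip
\emph{Case (b).} We use rational lengths. In the bases $(\cos kx,\sin kx)$, the seminorm $D_k$ is then continuous and periodic in $k$. So \eqref{H} holds with $\gamma=0$ provided that $D_k(\varphi)=0$ implies $\varphi=0$, for every $k>0$.

Root $\cK$ at a junction. Let $\cK_\e$ consist of $\e$ and all the edges below it. Let $Z_\e$ be the set of $k>0$ such that $k^2$ is an eigenvalue on $\cK_\e$, with a Dirichlet condition at the top and Kirchhoff conditions elsewhere. It suffices to arrange that
\begin{equation}\label{disj}
Z_\e\cap Z_{\e'}=\emptyset\qquad\text{whenever $\e\ne\e'$ and neither edge is below the other.}
\end{equation}
Indeed, let $D_k(\varphi)=0$, so that $\varphi$ vanishes at the root. By \eqref{disj}, $\varphi$ is nonzero on at most one of the subtrees $\cK_\e$ issuing from the root. The Kirchhoff condition then forces $\varphi=0$ on $\e$. Repeating the argument at the lower end of $\e$, and so on, we find $\varphi=0$.

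We choose the lengths one at a time, each edge coming after all those below it. Let $\e$ be the next edge, $\vv$ its lower end, and $q$ a common denominator of the lengths already chosen. Let $Z$ be the union of the $Z_{\e'}$ over the earlier edges which are not below $\e$. It is a finite union of progressions $\pi(x_i+2qj)$, $j\ge0$.

By induction, $Z$ does not meet $Z_{\e''}$ for any $\e''$ below $\e$. Hence, for $k\in Z$, a solution on $\cK_\e$ satisfying the Kirchhoff conditions below the top is determined by its value at $\vv$. On $\e$, at distance $x$ from $\vv$, it is a multiple of $\sin(kx+\pi y_i)$, where $y_i\in(0,1)$ depends only on the progression. So we need
\begin{equation}\label{arith}
(x_i+2qj)\ell_\e+y_i\notin\Z\qquad\text{for all }i,j .
\end{equation}
If $x_i$ is irrational, this excludes at most one rational $\ell_\e$. If $x_i$ is rational and $y_i$ is not, it excludes none. Let $q_1$ be a common denominator of the remaining pairs $(x_i,y_i)$, and take $\ell_\e=q_1r/s$ with positive integers $r,s$ and $s$ prime to $q_1$. If \eqref{arith} failed for such a pair, both $sy_i$ and $q_1y_i$ would be integers, contradicting $y_i\in(0,1)$. The admissible values of $\ell_\e$ are therefore dense.

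\medskip
\emph{Case (c).} All vertex values of $\varphi$ are $O(D_k)$. Writing $\varphi_\e=\varphi_\e(0)\cos kx+c_\e\sin kx$, we get $|c_\e\sin k\ell_\e|\le2D_k$, and $k^{-1}|\varphi_\e'|=|c_\e|+O(D_k)$ at both ends. Let $\e_1$ maximize $|c_\e|$. We may assume that $|c_{\e_1}|$ exceeds a large multiple of $D_k$. The bound on the sum of the derivatives then gives, at each end of $\e_1$, another bounded edge with $|c_\e|\ge c|c_{\e_1}|$. These two edges $\e_2,\e_3$ are distinct, since $\cK$ has no loops or multiple edges. Hence
\[
\|\varphi\|_{L^\infty(\cK)}\max_{1\le i\le3}|\sin k\ell_{\e_i}|\le CD_k .
\]
Since $\sum r^{-4/3}<\infty$, the Borel--Cantelli lemma shows that, for almost all lengths and all triples of distinct edges,
\[
\max_{i=2,3}\dist\big(r\ell_{\e_i}/\ell_{\e_1},\Z\big)\ge cr^{-2/3}\qquad\text{for all integers }r\ge1 .
\]
Taking for $r$ the integer nearest to $k\ell_{\e_1}/\pi$, we find $\max_i|\sin k\ell_{\e_i}|\ge ck^{-2/3}$ for large $k$. Thus \eqref{H} holds with $\gamma=2/3$. \qed

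\end{document}
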